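\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\ind{{\mathbf 1}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\eps{\varepsilon}
\def\hN{{\widehat N}}
\def\eqd{\stackrel{d}{=}}

\title{The cavity method for counting maximum matchings in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the prediction of Zdeborov\'a and M\'ezard for the exponential growth rate of the number of maximum matchings in an Erd\H{o}s--R\'enyi random graph, at every average degree. More generally, this rate is shown to converge along any locally convergent sequence of sparse graphs whose subgraphs without a giant component are almost forests. The condition holds for the classical ensembles of diluted random graphs, and it cannot be replaced by large girth. The proof combines the mass-transport approach to the cavity method with Edmonds' duality theory. On a Galton--Watson tree satisfying a non-degeneracy condition, the limit is expressed through three distributional equations, which we show to have a unique solution.
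\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph. A \textit{matching} is a set $M\subseteq E$ of pairwise disjoint edges, and the vertices that it does not cover are \textit{exposed}. We write $\nu(G)$ for the largest size of a matching and $\cN(G)$ for the number of matchings of that size. Both can be read from the lowest-order term of the \textit{monomer-dimer partition function}:
\begin{equation}
\label{eq:Z}
Z(G;z)\ =\ \sum_{M}z^{|V|-2|M|}\ \sim\ \cN(G)\,z^{|V|-2\nu(G)}\qquad(z\to0).
\end{equation}
Each edge of $M$ has activity $z^{-2}$, so $z\to0$ is the limit of \textit{infinite activity}, or zero temperature. When $G$ has a perfect matching, $\cN(G)$ is the hafnian of the adjacency matrix, and a permanent in the bipartite case. We are interested in the \textit{ground-state entropy} $|V|^{-1}\log\cN(G)$ as $|V|\to\infty$ with $|E|=O(|V|)$.

In 2006, Zdeborov\'a and M\'ezard \cite{zm} used the non-rigorous \textit{cavity method} to predict the asymptotics of all three quantities $Z$, $\nu$ and $\cN$ on sparse random graphs. The first two are now well understood. At fixed $z>0$, the prediction for $Z$ was confirmed in \cite{bn,bls,salez,ac}. The limit of $\nu/|V|$, due to Karp and Sipser \cite{ks} in the Erd\H{o}s--R\'enyi case, is known for all locally convergent sequences \cite{bls}. The third quantity is only a second-order term in the logarithm of (\ref{eq:Z}), and it raises two further questions.
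\begin{enumerate}
\item \textbf{Exchange of limits}: may one let $|V|\to\infty$ before $z\to0$? In other words, are maximum matchings as numerous, on the exponential scale, as nearly maximum ones?
\item \textbf{Resolution}: do the rescaled cavity messages converge as $z\to0$, and do the limiting equations determine them?
\end{enumerate}

The first question is a real one. Ab\'ert, Csikv\'ari, Frenkel and Kun \cite{acfk} showed that the ground-state entropy is not continuous under local convergence, and continuity fails even among graphs of large girth (Remark \ref{re:sharp}). Positive answers are known for trees of bounded degree \cite{meszaros}, for regular bipartite graphs that have large girth or are expanders \cite{acfk}, and for random regular graphs, where moments can be computed \cite{bm,janson95}. The argument for expanders rests on short augmenting paths, as in \cite{jv,gk}. A supercritical Erd\H{o}s--R\'enyi graph belongs to none of these classes. To our knowledge, even the existence of its limiting ground-state entropy was open.

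We answer question 1 for every sequence of graphs that is \textit{mesoscopically tree-like}, meaning that any subgraph with components of size $o(|V|)$ has only $o(|V|)$ independent cycles (Theorems \ref{th:near} and \ref{th:main}). No regularity, bipartiteness, expansion or degree bound is required. For question 2 we use the key idea of Salez \cite{salez}: solutions of a cavity equation are squeezed between two extreme configurations, and the Mass-Transport Principle forces these to have the same energy. At zero temperature part of the energy no longer depends on the messages, so it is not strictly increasing as in \cite{salez}. We show that the cases of equality still give uniqueness (Lemma \ref{lm:unique}), and obtain an explicit formula on Galton--Watson trees (Theorem \ref{th:gw}).

Here is the outcome in the Erd\H{o}s--R\'enyi case. We use the conventions $1/0=\infty$ and $1/\infty=0$, and set
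\begin{equation}
\label{eq:psi}
h(t)=-t\log t,\qquad \psi(t)=h(t)-h(1-t),\qquad
x(r,r')=\begin{cases}\frac{rr'}{1+rr'}&\textrm{if }r,r'\in(0,\infty),\\ 0&\textrm{otherwise.}\end{cases}
\end{equation}

\begin{theorem}[The Zdeborov\'a--M\'ezard formula]
\label{th:er}
Fix $c>0$, let $N$ be Poisson$(c)$, and let $a$ be the smallest root of $a=e^{-ce^{-ca}}$. There is a unique triple of laws on $[0,\infty]$ such that $\PP(\alpha>0)=\PP(\gamma=\infty)=a$ and
\begin{equation}
\label{eq:rdepoisson}
\alpha\eqd\frac{1}{1+\sum_{i=1}^{N}\beta_i},\qquad
\beta\eqd\frac{1}{\sum_{i=1}^{N}\alpha_i},\qquad
\gamma\eqd\frac{1}{\sum_{i=1}^{N}\gamma_i}.
\end{equation}
If $G_n$ is the Erd\H{o}s--R\'enyi graph with $n$ vertices and edge probability $c/n$, then
\begin{equation}
\label{eq:er}
\frac1n\log\cN(G_n)\ \xrightarrow[n\to\infty]{P}\ \EE\,h(\alpha)+c\,\EE\,\psi\big(x(\alpha,\beta)\big)+\frac c2\,\EE\,\psi\big(x(\gamma_1,\gamma_2)\big).
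\end{equation}
Here and below, indices denote i.i.d. copies, and variables in the same expression are independent unless a coupling is specified.
\end{theorem}

Up to notation, (\ref{eq:rdepoisson}) is the system that governs the evanescent parts of the cavity fields in \cite{zm}, and the right-hand side of (\ref{eq:er}) is the zero-temperature limit of the replica-symmetric entropy. The last term vanishes for $c\leq e$. It corresponds to the core left by the Karp--Sipser leaf-removal process.

Section \ref{sec:prelim} collects the definitions and the two known results on which we rely. Section \ref{sec:finite} compares nearly maximum matchings with maximum ones. Section \ref{sec:volume} deduces the convergence of the ground-state entropy, and Section \ref{sec:zero} computes the limit on Galton--Watson trees. The Appendix checks our hypothesis for random graphs.

\section{Preliminaries}
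\label{sec:prelim}

\subsection{The cavity method at positive temperature}

All sequences of finite graphs $G_n=(V_n,E_n)$ below satisfy $|V_n|\to\infty$ and $|E_n|=O(|V_n|)$. Such a sequence has \textit{random weak limit} $\cL$ if $G_n$, rooted at a uniform vertex $\circ$, converges in law to $\cL$ in the local topology on locally finite rooted graphs \cite{bs,al}. We write $\cL[\cdot]$ for the expectation under $\cL$ and $\partial i$ for the set of neighbours of $i$. The root has finite mean degree by Fatou's lemma. Moreover $\cL$ obeys the \textit{Mass-Transport Principle} \cite{al}: for Borel $F$, non-negative or bounded,
\begin{equation}
\label{eq:mtp}
\cL\Big[\sum_{i\in\partial\circ}F(G,\circ,i)\Big]=\cL\Big[\sum_{i\in\partial\circ}F(G,i,\circ)\Big].
\end{equation}

The \textit{cavity equation} for matchings, and the marginals attached to a solution, are
\begin{equation}
\label{eq:cavity}
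R_{i\to j}=\frac{1}{z+\sum_{k\in\partial i\setminus j}R_{k\to i}},\qquad
x_j=\frac{z}{W_j},\qquad x_{ij}=\frac{R_{i\to j}}{W_j}=x(R_{i\to j},R_{j\to i}),
\end{equation}
where $W_j=z+\sum_{i\in\partial j}R_{i\to j}$. Note that $x_j+\sum_{i\in\partial j}x_{ij}=1$.

Let $\pi$ be a degree distribution with mean $c\in(0,\infty)$ and generating function $\phi$. In the \textit{unimodular Galton--Watson tree} UGW$(\pi)$, the root has $N\sim\pi$ children, and every other vertex has an independent number of children distributed as $\hN$, where $\PP(\hN=k)=(k+1)\pi_{k+1}/c$. For $s\in[0,1]$, put
\begin{equation}
\label{eq:H}
f(s)=\EE\big[(1-s)^{\hN}\big],\qquad A(s)=1-\phi(1-s)-s\phi'(1-s),\qquad H(s)=\phi(1-f(s))-A(s).
\end{equation}
Thus $A(s)$ is the probability of at least two successes in $N$ independent trials of probability $s$.

The following is the case of matchings in \cite[Theorems 3 and 4, Remark 3]{salez}, written with activity $z^{-2}$ and messages $R/z$. The last item is from \cite{bls}.

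\begin{fact}
\label{fa:cavity}
Let $(G_n)$ have a random weak limit $\cL$ concentrated on trees.
\begin{enumerate}
\item For $z>0$, the cavity equation has $\cL$-a.s. a unique non-negative solution, which is the limit of its iterates started from $0$. As functions of $z$, the $zR_{i\to j}$ are non-decreasing and the $R_{i\to j}/z$ are non-increasing.
\item $\displaystyle \frac{\log Z(G_n;z)}{|V_n|}\ \to\ P(z):=\log z+\int_z^\infty\big(1-\cL[x_\circ(w)]\big)\frac{dw}{w}$.
\item $\displaystyle 1-\frac{2\nu(G_n)}{|V_n|}\ \to\ \rho:=\lim_{z\to0}\cL[x_\circ(z)]$.
\item If $\cL$ is UGW$(\pi)$, then $\rho=\max_{[0,1]}H$.
\end{enumerate}
\end{fact}

\subsection{Mesoscopically tree-like graphs}

The \textit{cycle rank} of a graph is the least number of edges whose removal leaves a forest.

\begin{definition}
\label{de:meso}
The sequence $(G_n)$ is \emph{mesoscopically tree-like} if for every $\eps>0$ there is $\eta>0$ such that, for all large $n$, every subgraph of $G_n$ whose components have at most $\eta|V_n|$ vertices has cycle rank at most $\eps|V_n|$.
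\end{definition}

The property passes to subsequences, and to arbitrary subgraphs on $\Theta(|V_n|)$ vertices. It excludes linearly many disjoint cycles of bounded length, so any random weak limit is concentrated on trees. Essentially this property of sparse random graphs underlies the work of Janson and Thomason on dismantling \cite{jt}.

\subsection{Edmonds' duality}

We use the optimality certificate produced by the weighted blossom algorithm \cite{edmonds}; see \cite{galil} for an exposition.

\begin{fact}
\label{fa:edmonds}
Let the edges of a finite graph $G$ carry positive weights $w$. There are a matching $M^*$ of maximum weight, numbers $y_v\geq0$ for $v\in V$, a family $\cB$ of odd subsets of $V$ (the \emph{blossoms}), any two of which are nested or disjoint, and numbers $\lambda_B\geq0$ for $B\in\cB$, such that:
\begin{enumerate}
\item $y_u+y_v+\sum_{B\ni u,v}\lambda_B\geq w_{uv}$ for every edge $uv$, with equality on $M^*$;
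\item $y_v=0$ whenever $M^*$ leaves $v$ exposed;
\item each blossom $B$ contains $(|B|-1)/2$ edges of $M^*$;
\item for each blossom $B$, contracting the maximal blossoms strictly inside $B$ turns $G[B]$ into a graph with a spanning cycle of length at least three.
\end{enumerate}
\end{fact}

\section{Nearly maximum matchings in finite graphs}
\label{sec:finite}

Let $\cN_k(G)$ be the number of matchings with at least $\nu(G)-k$ edges. This section is devoted to the following estimate, which does not require local convergence.

\begin{theorem}[No loss of entropy at the maximum size]
\label{th:near}
If $(G_n)$ is mesoscopically tree-like and $0\leq k_n=o(|V_n|)$, then
$$\cN_{k_n}(G_n)\ \leq\ e^{o(|V_n|)}\,\cN(G_n).$$
\end{theorem}

A nearly maximum matching can be far from every maximum one, as a long path shows. We prove instead that it differs from a nearest maximum matching essentially inside a forest, where the difference is determined by its endpoints. The forest is obtained by cutting the graph along level sets of Edmonds' dual variables.

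\subsection{The potential and the blossom tree}

Fix a mesoscopically tree-like sequence. We drop the index, write $n=|V|$, and understand asymptotic notation along the sequence. A \textit{fractional matching} is a map $q\colon E\to[0,1]$ with $q_v:=\sum_{e\ni v}q_e\leq1$ for all $v$. We write $q(F)=\sum_{e\in F}q_e$. Until the end of Section \ref{sec:cut}, we are given on each graph a matching $M$ and a fractional matching $q$ with
\begin{equation}
\label{eq:near}
|M|\geq\nu-o(n),\qquad q(E)\geq\nu-o(n).
\end{equation}

Apply Fact \ref{fa:edmonds} to the weights $w_e=2n+\ind_{\{e\in M\}}$. Then $M^*$ is a maximum matching, and it has the largest overlap with $M$ among maximum matchings. Let $D=M\triangle M^*$. If a component of $D$ had at least as many edges in $M$ as in $M^*$, switching it would increase the weight of $M^*$. Hence $D$ consists of exactly $\nu-|M|=o(n)$ disjoint alternating paths.

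The \textit{blossom tree} $T$ has one node for each blossom, and an additional root. Each blossom $B$ is joined to the smallest blossom strictly containing it, or to the root if there is none, by a link of length $\lambda_B/2$. We place each vertex of $G$ at the smallest blossom containing it, or at the root if there is none. The distance in $T$ between two vertices is then
$$d(u,v)=\frac12\sum_{B\,:\,|B\cap\{u,v\}|=1}\lambda_B\qquad(u\neq v).$$
For an edge $e=uv$ we write $d(e)=d(u,v)$, and call the path of $T$ between $u$ and $v$ the \textit{route} of $e$. Define the \textit{potential}
$$p_v=y_v+\frac12\sum_{B\ni v}\lambda_B-n\ \geq\ -n.$$
Item 1 of Fact \ref{fa:edmonds} becomes
\begin{equation}
\label{eq:slack}
p_u+p_v\ \geq\ \ind_{\{uv\in M\}}+d(u,v)\qquad\textrm{for all }uv\in E,\textrm{ with equality on }M^*.
\end{equation}

\begin{lemma}[Shape of the blossom tree]\mbox{}
\label{lm:tree}
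\begin{enumerate}
\item The routes of the edges of $M^*$ have no link in common.
\item For fixed $L$, a ball of radius $L$ in $T$ has total length $o(n)$, uniformly in its centre.
\item All but $o(n)$ of the vertices left exposed by $M^*$ satisfy $p_v=-n$.
\item $\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\#\{e\in M^*:d(e)>L\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By item 3 of Fact \ref{fa:edmonds}, at most one edge of $M^*$ leaves any given blossom. This is claim 1.

Fix $\eps>0$, take $\eta$ from Definition \ref{de:meso}, and call a blossom \textit{small} if it has at most $\eta n$ vertices, and \textit{large} otherwise. By item 4 of Fact \ref{fa:edmonds} and induction, $G[B]$ is connected and its cycle rank is at least the number of blossoms contained in $B$, including $B$. Apply Definition \ref{de:meso} to the disjoint union of the graphs $G[B]$ over the maximal small blossoms. It shows that for large $n$ there are at most $\eps n$ small blossoms. The minimal large blossoms are disjoint, so all large blossoms lie on at most $1/\eta$ paths from the root.

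In particular $T$ has at most $\eps n+1/\eta$ leaves other than the root. As $\eps$ is arbitrary, $T$ is a union of $o(n)$ paths. Each meets a ball of radius $L$ in length at most $2L$, which gives claim 2. There are also only $o(n)$ maximal blossoms, each containing at most one exposed vertex. An exposed vertex outside all blossoms has $p_v=-n$, which gives claim 3.

Finally, every blossom $B$ contains an edge of $M^*$, and the equality for that edge gives $\sum_{B'\supseteq B}\lambda_{B'}\leq2n+1$. The links joining large blossoms to their parents thus have total length at most $(n+1)/\eta$. By claim 1, at most $\eps n$ edges of $M^*$ are routed through any other link. Hence
$$\#\{e\in M^*:d(e)>L\}\leq\eps n+\frac{n+1}{\eta L},$$
and claim 4 follows.
\end{proof}

\subsection{Cutting along level sets}
\label{sec:cut}

For $\tau>0$, set $\sigma_\tau(v)=\ind_{\{p_v>\tau\}}-\ind_{\{p_v<-\tau\}}$. Since $p_u\geq-p_v$ on every edge, we always have $\sigma_\tau(u)+\sigma_\tau(v)\geq0$ there. Call the edge \textit{unbalanced at level $\tau$} if this sum is positive, and let $U_\tau$ be the set of such edges. Summing over edges and over vertices, which is the finite form of mass transport, shows that unbalanced edges carry little mass.

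\begin{lemma}[Balance]
\label{lm:balance}
For every $\eps>0$ there is $L$ such that, for all large $n$, every open interval of length $L$ in $(0,\infty)$ contains a level $\tau$ with $q(U_\tau)\leq\eps n$.
\end{lemma}

\begin{proof}
We first show that, uniformly in $\tau>0$,
\begin{equation}
\label{eq:balance}
q(U_\tau)\leq2\,|U_\tau\cap M^*|+o(n).
\end{equation}
Start from
$$q(U_\tau)\leq\sum_{uv\in E}q_{uv}\big(\sigma_\tau(u)+\sigma_\tau(v)\big)=\sum_{v}q_v\sigma_\tau(v).$$
Suppose $\tau<n$. The right-hand side is at most $\sum_v\sigma_\tau(v)+n-2q(E)$. Group the vertices along the edges of $M^*$. By claim 3 of Lemma \ref{lm:tree}, almost all exposed vertices have $\sigma_\tau=-1$, so
$$\sum_v\sigma_\tau(v)\leq2\,|U_\tau\cap M^*|-(n-2\nu)+o(n).$$
With (\ref{eq:near}), this gives (\ref{eq:balance}). If $\tau\geq n$, then $\sigma_\tau\geq0$ and almost all exposed vertices have $\sigma_\tau=0$. In that case $\sum_vq_v\sigma_\tau(v)\leq\sum_v\sigma_\tau(v)\leq2|U_\tau\cap M^*|+o(n)$.

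For $uv\in M^*$ we have $\int_0^\infty(\sigma_\tau(u)+\sigma_\tau(v))\,d\tau=p_u+p_v\leq1+d(u,v)$. The average of $|U_\tau\cap M^*|$ over an interval of length $L$ is therefore at most
$$\#\{e\in M^*:d(e)>\sqrt L\}+\frac{1+\sqrt L}{L}\,n.$$
Claim 4 of Lemma \ref{lm:tree} concludes the proof.
\end{proof}

Next, the paths of $D$ cannot linger in a region where both the potential and the position in $T$ are confined.

\begin{lemma}[Delocalisation]
\label{lm:deloc}
Fix $L>0$. Uniformly over intervals $J$ of length at most $L$ and nodes $b$ of $T$, the set
$$C=\{v\in V:\ |p_v|\in J,\ d(v,b)\leq L\}$$
contains $o(n)$ vertices of $D$.
\end{lemma}

\begin{proof}
Fix an integer $K$ and a number $L'$. Cut the paths of $D$ into at most $n/K+o(n)$ vertex-disjoint segments with at most $K$ vertices each. Discard the segments containing an edge $e\in M^*$ with $d(e)>L'$.

On a remaining segment $v_1,\ldots,v_m$, put $s_i=\pm p_{v_i}$ with alternating signs. By (\ref{eq:slack}), the signs can be chosen so that
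\begin{align*}
s_{i+1}-s_i&\geq1+d(v_i,v_{i+1})&&\textrm{if }v_iv_{i+1}\in M,\\
s_{i+1}-s_i&=-d(v_i,v_{i+1})&&\textrm{if }v_iv_{i+1}\in M^*.
\end{align*}
The vertices of $C$ on the segment fall into two classes, according as $s_i\in J$ or $s_i\in-J$. Consider a non-empty class, and let $Q$ be the subpath from its first vertex to its last. The total increment of $s$ along $Q$ is at most $L$, so
\begin{equation}
\label{eq:drift}
\sum_{e\in Q\cap M}\big(1+d(e)\big)\ \leq\ L+\sum_{e\in Q\cap M^*}d(e)\ \leq\ L+KL'.
\end{equation}
This has two consequences. First, $Q$ has at most $2|Q\cap M|+2\leq2L+2+2\sum_{e\in Q\cap M^*}d(e)$ vertices. Second, the routes of all edges of $Q$ stay within distance $2L+2KL'$ of $b$. By claims 1 and 2 of Lemma \ref{lm:tree}, the quantities $\sum_{e\in Q\cap M^*}d(e)$ therefore add up to $o(n)$ over all segments and both classes.

Altogether, the number of vertices of $D$ in $C$ is at most
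$$\frac{(4L+4)\,n}{K}+K\,\#\{e\in M^*:d(e)>L'\}+o(n).$$
Divide by $n$, and let $n$, then $L'$, then $K$ tend to infinity.
\end{proof}

\begin{lemma}[Separation]
\label{lm:separation}
For every $\eps>0$ and all large $n$, there is a partition of $V$ into parts $S_0,S_1,S_2,\ldots$ such that:
\begin{enumerate}
\item $S_0$ contains at most $\eps n$ vertices of $D$;
\item $|S_i|\leq\eps n$ for all $i\geq1$;
\item the edges joining different parts have total $q$-mass at most $\eps n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $K\geq1/\eps$, and let $L$ be given by Lemma \ref{lm:balance} for $\eps/(4K+4)$. We cut first according to $|p|$, and then according to the position in $T$.

Using quantiles, choose a set $I\subseteq[0,\infty)$ of at most $K+1$ points, including $0$, such that each component of $[0,\infty)\setminus I$ contains $|p_v|$ for at most $n/K$ vertices $v$. For each $t\in I$, pick a level as in Lemma \ref{lm:balance} in $(t,t+L)$, and another in $(t-L,t)$ if $t>L$. Let $U$ be the set of edges that are unbalanced at one of these levels. Then $q(U)\leq\eps n/2$.

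The chosen levels $\tau_1<\ldots<\tau_m$ divide $[0,\infty)$ into the intervals $[0,\tau_1],(\tau_1,\tau_2],\ldots,(\tau_m,\infty)$. Their preimages under $v\mapsto|p_v|$ will be called \textit{layers}. A layer is \textit{thin} if its interval meets $I$, in which case that interval has length at most $2L$. There are at most $K+1$ thin layers, and each other layer has at most $n/K$ vertices.

An edge $uv\notin U$ satisfies $\sigma_\tau(u)=-\sigma_\tau(v)$ at every chosen level, so its ends lie in the same layer. If that layer is thin, then
\begin{equation}
\label{eq:short}
d(u,v)\leq p_u+p_v\leq2L.
\end{equation}
Indeed, in the first layer $|p_u|,|p_v|\leq\tau_1<L$. In any other layer $p_u$ and $p_v$ have opposite signs, and their absolute values differ by at most $2L$.

Now choose a set $I'$ of at most $K+1$ nodes of $T$, including the root, such that each component of $T\setminus I'$ hosts at most $n/K$ vertices of $G$. To do so, repeatedly select a lowest node whose remaining subtree hosts more than $n/K$ vertices, and delete that subtree. Let $r(v)=d(v,I')$. By (\ref{eq:short}), $r$ changes by at most $2L$ along each edge outside $U$ that lies in a thin layer. Average over $r_0\in[2L,2L+2L/\eps]$, using $q(E)\leq n/2$. For some such $r_0$, those of these edges that join $\{r\leq r_0\}$ to $\{r>r_0\}$ have $q$-mass at most $\eps n/2$.

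Let $S_0$ consist of the vertices of the thin layers with $r\leq r_0$. Group the other vertices of the thin layers according to the component of $T\setminus I'$ that hosts them. These groups and the non-thin layers are the parts $S_1,S_2,\ldots$, so claim 2 holds. An edge joining two different groups is routed through $I'$, so it has $d>2r_0$ and belongs to $U$ by (\ref{eq:short}). This gives claim 3. Finally, $S_0$ is covered by $(K+1)^2$ sets as in Lemma \ref{lm:deloc}, with the fixed parameter $2L+2L/\eps$. This gives claim 1.
\end{proof}

\subsection{Proof of Theorem \ref{th:near}}

Let $\cM$ be the set of matchings with at least $\nu-k$ edges, and let $\mu_e$ be the proportion of them that contain $e$. Then $\mu$ is a fractional matching with $\mu(E)\geq\nu-k$. Fix a small $\theta>0$ and put $E_\theta=\{e:\mu_e\geq\theta\}$. By Markov's inequality, at least half of the $M\in\cM$ satisfy
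\begin{equation}
\label{eq:typical}
|M\setminus E_\theta|\leq2\theta|E|.
\end{equation}
We encode each such $M$ by a maximum matching and three small sets.

Let $\eta$ correspond to $\theta$ in Definition \ref{de:meso}. Construct $M^*$ and $D$ as above, and apply Lemma \ref{lm:separation} with
$$q=\tfrac12(\mu+\ind_{M^*}),\qquad\eps=\min(\eta,\theta^2).$$
For large $n$ its conclusion holds for all $M\in\cM$ at once, since otherwise a sequence of exceptions would contradict the lemma.

Each edge of $E_\theta\cup M^*$ has $q$-mass at least $\theta/2$, so at most $2\theta n$ of them join different parts. Remove these. By Definition \ref{de:meso}, removing at most $\theta n$ more destroys all cycles inside $S_1,S_2,\ldots$. Let $X$ be the set of removed edges, and let $F$ be the union of the acyclic components of $(E_\theta\cup M^*)\setminus X$. An edge of $D\setminus F$ lies in $M\setminus E_\theta$, or in $X$, or inside $S_0$. Write $\mathrm{odd}(\cdot)$ for the set of odd-degree vertices of an edge set. We have
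$$|X|\leq3\theta n,\qquad|D\setminus F|\leq2\theta|E|+4\theta n,\qquad|\mathrm{odd}(D)|\leq2k.$$

The data $\big(M^*,X,D\setminus F,\mathrm{odd}(D)\big)$ determine $M$. Indeed, $E_\theta$ does not depend on $M$, so the first two items determine the forest $F$. The last two determine
$$\mathrm{odd}(D\cap F)=\mathrm{odd}(D)\,\triangle\,\mathrm{odd}(D\setminus F).$$
A set of edges of a forest is determined by its odd-degree vertices. We thus recover $D\cap F$, then $D$, and then $M=M^*\triangle D$.

Since $|E|=O(n)$ and $k=o(n)$, counting the possible data yields
$$\frac12|\cM|\ \leq\ \cN(G)\,\exp\big(O(\theta\log(1/\theta))\,n+o(n)\big),$$
where the constant in $O(\cdot)$ does not depend on $\theta$. As $\theta$ is arbitrary, the theorem follows.\qed

\section{Convergence of the ground-state entropy}
\label{sec:volume}

\subsection{Main result: exchanging the two limits}

For a random weak limit $\cL$ concentrated on trees, define the \textit{Bethe entropy} (compare \cite{vontobel}) by
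$$S(z)=\cL\Big[h(x_\circ)+\frac12\sum_{i\in\partial\circ}\psi(x_{i\circ})\Big].$$

\begin{theorem}[Validity of the cavity method at zero temperature]
\label{th:main}
Let $(G_n)$ be a mesoscopically tree-like sequence with $|E_n|=O(|V_n|)$ and random weak limit $\cL$. Then $s(\cL):=\lim_{z\to0}S(z)$ exists, and
$$\frac{1}{|V_n|}\log\cN(G_n)\ \xrightarrow[n\to\infty]{}\ s(\cL).$$
\end{theorem}

\begin{remark}[Large girth is not enough]
\label{re:sharp}
On the $3$-regular tree, $R\to1/\sqrt2$ and $x_{ij}\to1/3$ as $z\to0$, so $s(\cL)=\frac12\log\frac43$. Now take a cubic bipartite graph $G_0$ of girth $g$, with a perfect matching $M_0$. Form a graph on $V(G_0)\times\{1,\ldots,K\}$ as follows. For each edge $uv$ of $G_0$ with $u$ white and $v$ black, join $(u,i)$ to $(v,i)$ if $uv\in M_0$, and to $(v,i+1)$ if $uv\notin M_0$ and $i<K$. This graph has girth at least $g$, and converges to the $3$-regular tree as $g,K\to\infty$. Yet the black vertices of level $1$ are leaves, and peeling off one level at a time shows that it has exactly one perfect matching.
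\end{remark}

\subsection{Proof of the main result}

We first put the limit in Fact \ref{fa:cavity} into Bethe form. For Galton--Watson trees a formula of this kind appears in \cite{ac}.

\begin{lemma}[Bethe formula]
\label{lm:bethe}
For every $z>0$, $P(z)=S(z)+\cL[x_\circ]\log z$.
\end{lemma}

\begin{proof}
Set
$$\Phi(z)=\cL\Big[\log W_\circ-\frac12\sum_{i\in\partial\circ}\log(1+R_{i\to\circ}R_{\circ\to i})\Big].$$
Messages are at most $1/z$ and the mean degree is finite, so $\Phi(z)-\log z\to0$ as $z\to\infty$. By Fact \ref{fa:cavity}, $\log R_{i\to j}$ is a $1$-Lipschitz function of $\log z$. Call its almost-everywhere derivative $\ell_{i\to j}\in[-1,1]$. Then $\Phi$ is Lipschitz in $\log z$, and almost everywhere
$$z\Phi'(z)=\cL\Big[x_\circ+\sum_{i\in\partial\circ}x_{i\circ}\ell_{i\to\circ}-\frac12\sum_{i\in\partial\circ}x_{i\circ}(\ell_{i\to\circ}+\ell_{\circ\to i})\Big]=\cL[x_\circ],$$
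by (\ref{eq:mtp}). Hence $\Phi=P$.

Next, (\ref{eq:cavity}) gives
$$\log W_\circ=x_\circ\log z+h(x_\circ)+\sum_{i\in\partial\circ}\big(h(x_{i\circ})+x_{i\circ}\log R_{i\to\circ}\big).$$
For fixed $z$ the term $x_{i\circ}\log R_{i\to\circ}$ is bounded, since $x_{i\circ}\leq R_{i\to\circ}/z\leq z^{-2}$. Under $\cL$, (\ref{eq:mtp}) lets us replace it by
$$\frac12x_{i\circ}\log(R_{i\to\circ}R_{\circ\to i})=\frac12x_{i\circ}\log\frac{x_{i\circ}}{1-x_{i\circ}}.$$
Substituting this in $\Phi$, together with $1+R_{i\to\circ}R_{\circ\to i}=1/(1-x_{i\circ})$, gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $n=|V|$ again, and put $g(z)=P(z)-\rho\log z$. For $z\leq1$ and $\eps>0$,
$$\cN(G)\ \leq\ z^{2\nu-n}Z(G;z)\ \leq\ \cN_{\eps n}(G)+2^{|E|}z^{2\eps n}.$$
Fix $\delta>0$. There is $\eps>0$ such that $\cN_{\eps n}\leq e^{\delta n}\cN$ for all large $n$, since otherwise Theorem \ref{th:near} would fail along a subsequence. If $z$ is small enough, then $2^{|E|}z^{2\eps n}\leq1$ for all large $n$. For all such $z$, Fact \ref{fa:cavity} gives
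$$g(z)-\delta\ \leq\ \liminf_{n\to\infty}\frac{\log\cN}{n}\ \leq\ \limsup_{n\to\infty}\frac{\log\cN}{n}\ \leq\ g(z).$$
The derivative of $g$ with respect to $\log z$ is $\cL[x_\circ(z)]-\rho$, which is non-negative and non-decreasing. Also $g\geq0$. Hence $g(0+)$ exists and is finite, and $n^{-1}\log\cN\to g(0+)$. Finally, by Lemma \ref{lm:bethe} and the monotonicity of that derivative,
$$0\ \leq\ S(z)-g(z)\ =\ \big(\cL[x_\circ(z)]-\rho\big)\log\frac1z\ \leq\ 2\big(g(\sqrt z)-g(z)\big)\ \xrightarrow[z\to0]{}\ 0.$$
This completes the proof.
\end{proof}

\section{The cavity equations at zero temperature}
\label{sec:zero}

We now take $\cL=\textrm{UGW}(\pi)$ and compute $s(\cL)$ under the following non-degeneracy condition. It is needed only for the explicit formula, not for Theorem \ref{th:main}.
\begin{equation}
\label{eq:star}
\textrm{Exactly one }a\in[0,1]\textrm{ satisfies }\ a=f(f(a)),\quad a\leq f(a),\quad H(a)=\max H.\tag{$*$}
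\end{equation}

\begin{theorem}[Explicit formula on Galton--Watson trees]
\label{th:gw}
Assume (\ref{eq:star}). There is a unique triple of laws on $[0,\infty]$ such that $\PP(\alpha>0)=\PP(\gamma=\infty)=a$ and
\begin{equation}
\label{eq:rde}
\alpha\eqd\frac{1}{1+\sum_{i=1}^{\hN}\beta_i},\qquad
\beta\eqd\frac{1}{\sum_{i=1}^{\hN}\alpha_i},\qquad
\gamma\eqd\frac{1}{\sum_{i=1}^{\hN}\gamma_i}.
\end{equation}
Moreover,
$$s(\cL)=\EE\,h\bigg(\frac{1}{1+\sum_{i=1}^N\beta_i}\bigg)+c\,\EE\,\psi\big(x(\alpha,\beta)\big)+\frac c2\,\EE\,\psi\big(x(\gamma_1,\gamma_2)\big).$$
\end{theorem}

\subsection{Uniqueness by conservation of energy}

We identify $[0,\infty]$-valued variables with their laws, and write $\preceq$ for the stochastic order. The supremum $X\vee Y$ and infimum $X\wedge Y$ in this order are the maximum and minimum under the quantile coupling. The \textit{atoms} of a law will always mean its masses at $0$ and $\infty$. Define
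$$\Gamma X=\frac{1}{\sum_{i=1}^{\hN}X_i},\qquad\Gamma_1X=\frac{1}{1+\sum_{i=1}^{\hN}X_i},\qquad U(X,Y)=c\,\EE\,x(X,Y).$$
The maps $\Gamma$ and $\Gamma_1$ reverse $\preceq$, and the atoms of the image depend only on those of $X$. The \textit{energy} $U$ is symmetric. Among laws with prescribed atoms it is non-decreasing in each argument, and strictly so when the other argument charges $(0,\infty)$.

For i.i.d. variables, the Mass-Transport Principle takes the form
\begin{equation}
\label{eq:gwmtp}
c\,\EE\,F\Big(X_0,\sum_{j=1}^{\hN}X_j\Big)=\EE\sum_{i=1}^NF\Big(X_i,\sum_{j\leq N,\,j\neq i}X_j\Big),
\end{equation}
which is immediate from the definition of $\hN$. It yields
\begin{align}
\label{eq:E1}
U(X,\Gamma X)&=\PP\big(X_1,\ldots,X_N\textrm{ are all finite and at least two are positive}\big),\\
\label{eq:E2}
U(\Gamma_1X,X)&=\PP\big(X_1,\ldots,X_N\textrm{ are all finite}\big)-\EE\,\frac{1}{1+\sum_{i=1}^NX_i}.
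\end{align}
If $(\alpha,\beta)$ solves the first two equations of (\ref{eq:rde}) and $s=\PP(\alpha>0)$, then $\PP(\beta=\infty)=f(s)$ and $s=f(f(s))$. Computing $U(\alpha,\beta)$ by (\ref{eq:E1}) and by (\ref{eq:E2}), we get
\begin{equation}
\label{eq:exposed}
\EE\,\frac{1}{1+\sum_{i=1}^N\beta_i}=H(s).
\end{equation}

\begin{lemma}[Uniqueness]
\label{lm:unique}
Under (\ref{eq:star}), the system (\ref{eq:rde}) has at most one solution with $\PP(\alpha>0)=\PP(\gamma=\infty)=a$.
\end{lemma}

\begin{proof}
Take two solutions, the second marked by primes. Corresponding laws have the same atoms, as these are determined by $a$.

Put $\alpha^+=\alpha\vee\alpha'$ and $\beta^-=\beta\wedge\beta'$. Then $\Gamma\alpha^+\preceq\beta^-$ and $\alpha^+\preceq\Gamma_1\beta^-$. Hence
$$A(a)=U(\alpha^+,\Gamma\alpha^+)\leq U(\alpha^+,\beta^-)\leq U(\Gamma_1\beta^-,\beta^-)=\phi(1-f(a))-\EE\,\frac{1}{1+\sum_{i=1}^N\beta_i^-}.$$
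The last expectation is thus at most $H(a)$, which by (\ref{eq:exposed}) is its value for $\beta$. It is strictly decreasing in the stochastic order and $\beta^-\preceq\beta$, so $\beta^-\eqd\beta$. Likewise $\beta^-\eqd\beta'$. Therefore $\beta\eqd\beta'$ and $\alpha\eqd\alpha'$.

For the third equation, $\PP(\gamma=0)=1-f(a)$, so there is nothing to prove if $a=f(a)$. Assume $a<f(a)$. Then $\PP(\hN\geq2)>0$. Otherwise $f$ would be affine with a cycle of length two, so $f(s)=1-s$ and $H$ would be constant, contradicting (\ref{eq:star}).

Put $\gamma^+=\gamma\vee\gamma'$ and $\gamma^-=\gamma\wedge\gamma'$. As before $\Gamma\gamma^+\preceq\gamma^-$ and $\gamma^+\preceq\Gamma\gamma^-$, so
$$U(\gamma^+,\Gamma\gamma^+)\leq U(\gamma^+,\gamma^-)\leq U(\Gamma\gamma^-,\gamma^-).$$
By (\ref{eq:E1}) the two ends are equal, and strict monotonicity gives $\Gamma\gamma^+\eqd\gamma^-$. Let $(\gamma_i,\gamma_i')$ be i.i.d. copies of the quantile coupling. With sums running from $1$ to $\hN$,
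$$\frac{1}{\sum\max(\gamma_i,\gamma_i')}\ \leq\ \frac{1}{\max\big(\sum\gamma_i,\sum\gamma_i'\big)}.$$
The left-hand side has law $\gamma^-$. The right-hand side is stochastically smaller than both $\gamma$ and $\gamma'$, hence than $\gamma^-$. The two sides are therefore almost surely equal.

On $\{\gamma_1\neq\gamma_1'\}$ both values are finite, because the atoms agree. Suppose that $\{\gamma_1<\gamma_1'\}$ and $\{\gamma_1>\gamma_1'\}$ both had positive probability. Then, with positive probability, all $\hN\geq2$ pairs would be of these two kinds and both kinds would occur, making the inequality strict. So $\gamma$ and $\gamma'$ are stochastically ordered. Both are fixed by the order-reversing map $\Gamma$, so they are equal in law.
\end{proof}

\subsection{Proof of Theorem \ref{th:gw}}

By Fact \ref{fa:cavity}, the message sent to the root by a child is a function of the subtree of that child. These messages are thus i.i.d. and independent of $N$, and their law satisfies $R\eqd1/(z+\sum_{i=1}^{\hN}R_i)$. Write $W=z+\sum_{i=1}^NR_i$. By (\ref{eq:gwmtp}),
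\begin{equation}
\label{eq:Sgw}
S(z)=\EE\,h(z/W)+\frac c2\,\EE\,\psi\big(x(R_1,R_2)\big).
\end{equation}

By compactness, $(zR,R/z,R)$ converges in law along some sequence $z\to0$ to a triple $(\alpha,\beta,\gamma)$ with values in $[0,1]\times[0,\infty]^2$. All limits below are along this sequence. By Skorokhod's theorem we may assume that each i.i.d. copy converges almost surely to a coupled triple $(\alpha_i,\beta_i,\gamma_i)$. Addition and inversion are continuous on $[0,\infty]$, so the three marginal laws solve (\ref{eq:rde}). In particular $\beta>0$ almost surely.

Let $a_1=\PP(\alpha>0)$ and $a_2=\PP(\gamma=\infty)$. By (\ref{eq:rde}), both are fixed points of $f\circ f$, and $\PP(\beta=\infty)=f(a_1)$, $\PP(\gamma>0)=f(a_2)$. The inclusions
\begin{equation}
\label{eq:inclusions}
\{\alpha>0\}\subseteq\{\gamma=\infty\}\subseteq\{\gamma>0\}\subseteq\{\beta=\infty\}
\end{equation}
give $a_1\leq a_2\leq f(a_2)\leq f(a_1)$. We claim that $a_1=a_2=a$, so that no mass is lost at scales intermediate between $z$, $1$ and $1/z$. By (\ref{eq:star}) and Fact \ref{fa:cavity}, it suffices to show that $H(a_1)=H(a_2)=\rho$.

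For $a_1$, this is (\ref{eq:exposed}), because $z/W\to1/(1+\sum_{i=1}^N\beta_i)$. For $a_2$, fix $\tau>0$ and consider the energy carried by edges with one large and one small message,
$$c\,\EE\big[x(R_1,R_2)\,\ind_{\{R_1>\tau,\ R_2<1/\tau\}}\big].$$
We may expand either $R_2$ or $R_1$ by the recursion, and then apply (\ref{eq:gwmtp}). This gives
\begin{equation}
\label{eq:twoways}
\EE\sum_{i=1}^N\frac{R_i}{W}\ind_{\{R_i>\tau,\ W-R_i>\tau\}}\ =\ \EE\sum_{i=1}^N\frac{R_i}{W}\ind_{\{R_i<1/\tau,\ W-R_i<1/\tau\}}.
\end{equation}
Both sums lie in $[0,1]$. Let $z\to0$ and then $\tau\to\infty$. The left-hand sum tends to $1$ if at least two of $\gamma_1,\ldots,\gamma_N$ are infinite, and to $0$ otherwise. The right-hand sum, increased by $z/W$, tends to $1$ if all of them vanish, and to $0$ otherwise. Since $\EE[z/W]\to\rho$, bounded convergence turns (\ref{eq:twoways}) into
$$A(a_2)=\phi(1-f(a_2))-\rho.$$
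This says that $H(a_2)=\rho$, and proves the claim. With Lemma \ref{lm:unique}, we have existence and uniqueness.

The first and last inclusions in (\ref{eq:inclusions}) are now almost sure equalities. Thus exactly one of the events $\{\alpha>0\}$, $\{\beta<\infty\}$, $\{0<\gamma<\infty\}$ occurs. Consider the product $R_1R_2$. It tends to $\alpha_1\beta_2$ if $\alpha_1>0$ and $\beta_2<\infty$, to $\beta_1\alpha_2$ in the symmetric case, and to $\gamma_1\gamma_2$ if both $\gamma_1,\gamma_2\in(0,\infty)$. In all other cases it tends to $0$ or $\infty$. As $\psi$ is continuous and $\psi(0)=\psi(1)=0$, the convention (\ref{eq:psi}) gives
$$\psi\big(x(R_1,R_2)\big)\ \to\ \psi\big(x(\alpha_1,\beta_2)\big)+\psi\big(x(\beta_1,\alpha_2)\big)+\psi\big(x(\gamma_1,\gamma_2)\big)\qquad\textrm{a.s.}$$
Bounded convergence in (\ref{eq:Sgw}) yields the formula for $s(\cL)$.\qed

\subsection{The Erd\H{o}s--R\'enyi case}

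\begin{proof}[Proof of Theorem \ref{th:er}]
By the Appendix, $n^{-1}\log\cN(G_n)\to s(\cL)$ in probability, where $\cL$ is the UGW tree with Poisson$(c)$ degrees. Here $\hN\eqd N$, so the formula of Theorem \ref{th:gw} becomes (\ref{eq:er}). It remains to check (\ref{eq:star}) and to identify $a$.

We have $f(s)=e^{-cs}$. With $k(s)=f(f(s))-s$, a computation gives
$$H'=c^2f\,k,\qquad k''=c^3f\cdot(f\circ f)\cdot(cf-1).$$
So $k$ has at most three zeros counted with multiplicity, and $k(0)>0>k(1)$. The map $f$ is an involution of these zeros with exactly one fixed point. Hence there are one or three distinct zeros. If there is one, it is fixed by $f$ and is the only maximiser of $H$.

If there are three, they are simple and can be written $a<b<f(a)$. Then $H$ increases up to $a$, decreases up to $b$, increases up to $f(a)$ and decreases afterwards. The expression $H(s)=f(f(s))+f(s)+csf(s)-1$ shows that $H(a)=H(f(a))$. The maximisers are thus $a$ and $f(a)$, and only the first satisfies $s\leq f(s)$. In both cases (\ref{eq:star}) holds with $a$ the smallest zero of $k$.
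\end{proof}

\section*{Appendix: random graphs are mesoscopically tree-like}

\begin{lemma}
\label{lm:random}
Let $G_n$ be a random graph on $n$ labelled vertices. Suppose that for some constant $C\geq1$, all large $n$ and every set $F$ of pairs of vertices,
\begin{equation}
\label{eq:spread}
\PP(F\subseteq E_n)\leq C^n\,(C/n)^{|F|}.
\end{equation}
Then almost surely $(G_n)$ satisfies the condition of Definition \ref{de:meso}.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and let $j=\lceil\eps n\rceil$. Suppose that some subgraph has components of size at most $\eta n$ and cycle rank more than $\eps n$. Then $G_n$ contains a forest with components of size at most $\eta n$, together with $j$ further edges, each joining two vertices of the same tree. Given the forest, these edges are chosen among at most $\eta n^2/2$ pairs. By a union bound, the probability of this event is at most
$$C^n\Big(1+\frac Cn\Big)^{\binom n2}\Big(\frac{e\eta n^2}{2j}\cdot\frac Cn\Big)^j\ \leq\ C^ne^{Cn/2}\Big(\frac{eC\eta}{2\eps}\Big)^{j}.$$
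For small $\eta$ this is at most $e^{-n}$. Apply the Borel--Cantelli lemma for each rational $\eps$.
\end{proof}

Condition (\ref{eq:spread}) clearly holds when the edges are independent with probabilities $O(1/n)$. This covers Erd\H{o}s--R\'enyi graphs, their bipartite versions and sparse block models.

It also holds for the uniform simple graph with prescribed degrees $(d_v)$, provided that $2m:=\sum d_v=\Theta(n)$ and $\sum d_v^2=O(n)$. Indeed, the configuration model contains a given set $F$ of at most $m$ pairs with probability at most
$$\frac{\prod_vd_v!}{(2m-1)(2m-3)\cdots(2m-2|F|+1)}\ \leq\ e^{\sum_vd_v^2}\Big(\frac em\Big)^{|F|},$$
and it is simple with probability bounded away from zero \cite{janson09}.

If moreover the empirical degree distribution tends to $\pi$, these graphs converge locally in probability to UGW$(\pi)$. The same is true of Erd\H{o}s--R\'enyi graphs with $\pi$ Poisson \cite{hofstad}, and in both cases $|E_n|/n$ converges in probability. Every subsequence therefore has a further subsequence along which Theorem \ref{th:main} applies almost surely. In both models we conclude that
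$$\frac1n\log\cN(G_n)\ \xrightarrow[n\to\infty]{P}\ s\big(\textrm{UGW}(\pi)\big).$$

\end{document}
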